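\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent\textbf{Proof:}\ }{\hfill$\square$\par\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inf}{\operatorname{I}}

\title{Ergodicity and Mixing of the Planar L\'evy Transformation\\
and of Scale Invariant Rotations\\ of Complex Brownian Motion}
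\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the L\'evy transformation $Z\mapsto\int(\bar Z/|Z|)\,dZ$ of planar
Brownian motion is mixing of all orders. More generally, let $\gamma$ be a smooth
scale invariant function of modulus one on $\C^d\setminus\{0\}$. We show that
$Z\mapsto\int\gamma(Z)\,dZ$ is ergodic if and only if $\gamma$ is not constant,
and that in the plane it is then mixing of all orders. As an application, we
identify the divergent conformal martingales whose law is preserved by such a
transformation.

\medskip\noindent\textbf{AMS subject classification:} 60J65, 37A25, 60H05.
\end{abstract}

\section{Introduction}

For a real Brownian motion $B$, the process $\int\operatorname{sgn}(B)\,dB$ is
again a Brownian motion, and $|B|$ is its Skorokhod reflection. Whether this map,
the L\'evy transformation, is ergodic was recorded as an open question by Revuz
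and Yor \cite{RY}. Dubins and Smorodinsky \cite{DS} answered it for a random walk
analogue, and Dubins, \'Emery and Yor \cite{DEY} related it to a characterization
of Ocone martingales. Malric \cite{M} proved that almost every orbit is dense (see
also Brossard and Leuridan \cite{BL}), and Prokaj \cite{P1,P2} reduced mixing and
exactness to a property of the small values of the iterates. Very recently, Ling
\cite{L} established this property and thereby proved that the one-dimensional
transformation is exact.

\medskip
In any dimension, integrating a predictable orthogonal matrix against Brownian
motion preserves Wiener measure. Much less is known about the ergodic theory of
these rotations. \"Ust\"unel and Zakai \cite{UZ1} characterized the ergodic and
the mixing ones when the rotation is deterministic. In \cite{UZ2} they treated two
special classes of random rotations and gave necessary conditions in general.
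Prokaj \cite[Theorem 1]{P1} showed that, in every dimension, mixing is equivalent
to the decay of the covariation between the path and its $n$-th iterate. The
difficulty lies in proving this decay for a given nonlinear rotation.

\medskip
The basic example beyond dimension one is the \emph{planar L\'evy transformation}
\begin{equation}\label{planar}
Z\longmapsto\int_0^\cdot\frac{\bar Z_u}{|Z_u|}\,dZ_u .
\end{equation}
Its real part drives the Bessel process $|Z|$, and its imaginary part drives the
winding of $Z$ (cf.\ Stroock and Yor \cite{SY}). The one-dimensional arguments
rely on the zeros of the iterates, at which excursions can be flipped without
changing the later iterates. No such device exists for \eqref{planar}. The iterates
never return to the origin, and for every $s>0$ the value $Z_s$ and the transformed
path together determine $Z$ on $[s,\infty)$.

\medskip
Our purpose is to settle the ergodicity problem for \eqref{planar} and, more
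generally, for the transformations
\begin{equation}\label{T}
(TZ)_t=\int_0^t\gamma(Z_u)\,dZ_u,\qquad t\ge0,
\end{equation}
where $Z$ is a Brownian motion in $\C^d$ and $\gamma$ is a smooth complex function
of modulus one which is homogeneous of degree zero. We prove that $T$ is weakly
mixing, hence ergodic, unless $\gamma$ is constant (Theorem \ref{ergodic}). For
$d=1$ we prove that it is then mixing of all orders (Theorem \ref{mixing}). To our
knowledge, ergodicity was not known for any non-constant $\gamma$. The proof has
two ingredients. First, the first $n$ iterates solve a triangular system, whose
flow preserves Lebesgue measure. Together with scaling, this bounds their entropy
production by a multiple of $n$. Second, the quadratic variation of the phase
accumulated over $n$ iterations is, up to an exact divergence, the sum of the
quadratic variations of the $n$ individual phases. The entropy bound controls the
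divergence, so the individual phases cannot cancel each other.

\medskip
Section 2 fixes the notation. Section 3 proves the entropy bound and derives an
estimate for divergences. Section 4 studies the oscillations of the accumulated
phase, and Section 5 contains the main results.

\section{Rotations of Wiener space, their iterates and entropy}

This section collects the definitions and standard facts used below. For stochastic
calculus we refer to Revuz and Yor \cite{RY}.

\subsection{Scale invariant rotations}

We identify $\C^d$ with $\R^{2d}$. We write $x\cdot y$ for the Euclidean scalar
product and $J$ for the antisymmetric map given by multiplication by $i$. Sums over
$e$ run over the canonical basis of $\R^{2d}$. Let $\Pp$ be Wiener measure on the
space $\Omega$ of continuous $\C^d$-valued paths starting from $0$. Let $Z$ be the
canonical process and $(\cF_t)$ its completed filtration. Put
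$U=\C^d\setminus\{0\}$. Throughout the paper, $\gamma$ satisfies:
\begin{itemize}
\item[(A1)] $\gamma:U\to\C$ is of class $C^\infty$ and $|\gamma|=1$;
\item[(A2)] $\gamma(cz)=\gamma(z)$ for all $c>0$ and $z\in U$.
\end{itemize}
We set $\gamma(0)=1$. Locally on $U$ we have $\gamma=e^{i\phi}$. The vector field
$a:=\nabla\phi$ is defined on all of $U$ and is homogeneous of degree $-1$. By
L\'evy's characterization, \eqref{T} defines a map $T$ of $\Omega$ which preserves
$\Pp$. Its invariant $\sigma$-field is denoted by $\cI$.

\begin{definition}
The map $T$ is \emph{ergodic} if $\cI$ is trivial. It is \emph{weakly mixing} if
every $F\in L^2(\Pp;\C)$ with $F\circ T=\lambda F$ for some $|\lambda|=1$ is
constant. It is \emph{mixing of all orders} if, for all $p\ge2$ and all bounded
measurable $F_1,\dots,F_p$,
\[
\E\Big[\prod_{l=1}^pF_l\circ T^{n_l}\Big]\longrightarrow\prod_{l=1}^p\E[F_l]
\qquad\text{as }\min_l\,(n_{l+1}-n_l)\to\infty .
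\]
\end{definition}

\subsection{Stochastic calculus for the iterates}

Let $Z^j=T^jZ$. Then
\[
dZ^j_t=h^j_t\,dZ_t,\qquad h^j_t:=\prod_{l<j}\gamma(Z^l_t).
\]
Each $Z^j$ is a Brownian motion. Hence, for $n\ge1$, the process
$X_t:=(Z^0_t,\dots,Z^{n-1}_t)$ a.s.\ stays in $U^n$ for all $t>0$. We usually
suppress the dependence on $n$.

For $x=(x_0,\dots,x_{n-1})\in U^n$ and $0\le j\le n$, let
$H_j(x)=\prod_{l<j}\gamma(x_l)$, and let $R_j(x)$ be the rotation of $\R^{2d}$ given
by multiplication by $H_j(x)$. For smooth $f:U^n\to\R$ and $V:U^n\to\R^{2d}$, define
\[
Df=\sum_{j<n}R_j^{-1}\nabla_jf,\qquad
\cL f=\frac12\sum_e\sum_{j,l<n}\nabla_j\nabla_lf\,(R_je,R_le),\qquad
\Div V=\sum_e D(V\cdot e)\cdot e,
\]
where $\nabla_j$ is the gradient in $x_j$. It\^o's formula reads
\begin{equation}\label{ito}
df(X_t)=Df(X_t)\cdot dZ_t+\cL f(X_t)\,dt,\qquad
\sum_e d\langle V(X)\cdot e,\,Z\cdot e\rangle_t=\Div V(X_t)\,dt .
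\end{equation}
We have the product rules
\begin{equation}\label{product}
\cL(fg)=f\cL g+g\cL f+Df\cdot Dg,\qquad \Div(fV)=f\Div V+Df\cdot V .
\end{equation}
These expressions are extended to complex valued $f$ and $g$ by linearity. In doing
so, the scalar $i$ is never identified with the map $J$. For example, $\Div(fV)$
means $\Div(V\operatorname{Re}f)+i\Div(V\operatorname{Im}f)$. A function on $U^n$
which appears in an integral with respect to $du$ is evaluated at $X_u$.

\subsection{Entropy}

We write $\Ent(Y)$ for the differential entropy of a random vector and $\Inf(W;Y)$
for mutual information. We use the following facts (cf.\ Cover and Thomas \cite{CT},
Dupuis and Ellis \cite{DE}). If the entropies are finite, then
$\Inf(W;Y)=\Ent(Y)-\Ent(Y\,|\,W)$. Mutual information does not increase when $W$ is
replaced by a function of $W$, and it is lower semicontinuous under convergence in
law of $(W,Y)$. For given variances of the coordinates, entropy is maximized by
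independent Gaussian coordinates. Finally, a law with mean $m$ has relative entropy
at least $|m|^2/(2\tau)$ with respect to $\mathcal N(0,\tau\,\mathrm{Id})$.
Consequently,
\begin{equation}\label{mean}
\E\big|\E[\Delta\,|\,Y]\big|^2\le2\tau\,\Inf(\Delta;Y)
\qquad\text{if }\Delta\sim\mathcal N(0,\tau\,\mathrm{Id}).
\end{equation}

\section{Entropy production of the iterates}

We first show that $X_t$ carries little information on the recent increments of
$Z$. We then turn this into an estimate for time integrals of divergences. We do
not need to know whether $X_t$ has a density.

\subsection{An information inequality}

\begin{lemma}\label{info}
For all $n\ge1$ and $0<s<t$,
\[
\Inf(Z_t-Z_s;X_t)\le dn\log(t/s).
\]
\end{lemma}

\begin{pf}
Let $\xi=(\xi^0,\dots,\xi^{n-1})$ be a standard Gaussian vector of $(\R^{2d})^n$,
independent of $Z$. For $\varepsilon>0$, define
$Y^\varepsilon=(Y^{\varepsilon,0},\dots,Y^{\varepsilon,n-1})$ recursively by
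\[
Y^{\varepsilon,j}_u=\varepsilon\xi^j+\int_0^u\prod_{l<j}\gamma(Y^{\varepsilon,l}_r)\,dZ_r,
\]
and write $Y$ for the process with $\varepsilon=1$.

Fix $0\le u<v$ and let $W=(Z_r-Z_u)_{u\le r\le v}$. By induction on $j$, the path
$(Y^j_r-Y^j_u)_{u\le r\le v}$ is a.s.\ a Borel function of
$(Y^0_u,\dots,Y^{j-1}_u,W)$. Thus $Y_v=\Psi_W(Y_u)$, where
\[
\Psi_w(y)=\big(y_j+F_j(y_0,\dots,y_{j-1},w)\big)_{j<n}
\]
for some Borel functions $F_j$. For every $w$, the map $\Psi_w$ is a Borel
bijection, and it preserves Lebesgue measure by Fubini's theorem. Moreover, $W$ is
independent of $Y_u$. The case $u=0$ shows that $Y_v$ has a bounded density. Each of
its $2dn$ real coordinates has variance $1+v$, so $\Ent(Y_v)$ is finite and
\begin{equation}\label{maxent}
\Ent(Y_v)-\Ent(Y_0)\le dn\log(1+v).
\end{equation}
For general $u$ we obtain $\Ent(Y_v\,|\,W)=\Ent(Y_u)$, and therefore
\begin{equation}\label{increment}
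0\le\Inf(Z_v-Z_u;Y_v)\le\Inf(W;Y_v)=\Ent(Y_v)-\Ent(Y_u).
\end{equation}
Put $q=t/s$ and $\iota_k=\Inf(Z_{q^kt}-Z_{q^ks};Y_{q^kt})$. Since $q^kt=q^{k+1}s$,
the bounds \eqref{increment} telescope, and \eqref{maxent} gives
$\sum_{0\le k<K}\iota_k\le dn\log(1+q^Ks)$. Hence
$\liminf_k\iota_k\le dn\log q$.

By (A2) and Brownian scaling, $\iota_k=\Inf(Z_t-Z_s;Y^\varepsilon_t)$ with
$\varepsilon=q^{-k/2}$. Furthermore,
\[
\E|Y^{\varepsilon,j}_u-Z^j_u|^2=2d\varepsilon^2
+2d\int_0^u\E\Big|\prod_{l<j}\gamma(Y^{\varepsilon,l}_r)-h^j_r\Big|^2dr .
\]
The function $\gamma$ is bounded and continuous on $U$, and $Z^l_r\in U$ a.s.\ for
$r>0$. An induction on $j$ therefore shows that the right-hand side tends to $0$
with $\varepsilon$, for every $u$. Thus $Y^\varepsilon_t\to X_t$ in $L^2$, and the
lemma follows by lower semicontinuity.
\end{pf}

\subsection{Time integrals of divergences}

The next statement compares forward and backward stochastic integrals, in the
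spirit of Lyons and Zheng \cite{LZ}. The idea of controlling the backward drift by
entropy goes back to F\"ollmer \cite{F}.

\begin{proposition}\label{divergence}
Let $n\ge1$ and $0<s<t$. There is a measurable $\R^{2d}$-valued process $b$ on
$[s,t]$ with
\begin{equation}\label{energy}
\E\int_s^t|b_u|^2du\le2dn\log(t/s)
\end{equation}
such that, for every smooth, bounded and Lipschitz $V:(\C^d)^n\to\R^{2d}$,
\begin{equation}\label{diverror}
\Big\|\int_s^t\Div V\,du-\int_s^tV\cdot b_u\,du\Big\|_{L^2(\Pp)}
\le2\Big(\E\int_s^t|V|^2du\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{pf}
Divide $[s,t]$ by points $t_l$ into intervals of equal length $\tau$. Set
\[
\Delta_l=Z_{t_{l+1}}-Z_{t_l},\qquad m_l=\E[\Delta_l\,|\,X_{t_{l+1}}],\qquad
b^\tau_u=m_l/\tau\quad\text{for }t_l\le u<t_{l+1}.
\]
By Lemma \ref{info} and \eqref{mean},
$\E|m_l|^2\le2dn\tau\log(t_{l+1}/t_l)$, so $b^\tau$ satisfies \eqref{energy}. Along
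a sequence $\tau\to0$, it converges weakly in $L^2(du\otimes\Pp)$ to a process $b$,
which also satisfies \eqref{energy}.

Write $V_l=V(X_{t_l})$ and consider
\begin{equation}\label{backward}
N^\tau:=\sum_lV_{l+1}\cdot(\Delta_l-m_l)
=\sum_lV_l\cdot\Delta_l+\sum_l(V_{l+1}-V_l)\cdot\Delta_l-\sum_lV_{l+1}\cdot m_l .
\end{equation}
Let $\mathcal H_l$ be generated by $X_{t_{l+1}}$ and the increments of $Z$ after
$t_{l+1}$. These increments are independent of $\cF_{t_{l+1}}$, so
$\E[\Delta_l\,|\,\mathcal H_l]=m_l$. As in the preceding proof, $X_u$ is a.s.\
$\mathcal H_l$-measurable for $u\ge t_{l+1}$. Hence so are the terms of $N^\tau$
with index larger than $l$, and the terms of $N^\tau$ are orthogonal. Since $V$ is
Lipschitz, $\|(V_{l+1}-V_l)\cdot\Delta_l\|_{L^2}=O(\tau)$ uniformly in $l$.
Therefore
\[
\E|N^\tau|^2\le\sum_l\E(V_{l+1}\cdot\Delta_l)^2
=\tau\sum_l\E|V_l|^2+O(\sqrt\tau)\longrightarrow\E\int_s^t|V|^2du .
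\]

We now pass to the limit on the right-hand side of \eqref{backward}. The first sum
converges in $L^2$ to $\int_s^tV(X_u)\cdot dZ_u$. The second is bounded in $L^2$
and converges in probability to $\int_s^t\Div V\,du$, by \eqref{ito}. The third
converges weakly in $L^2$ to $\int_s^tV\cdot b_u\,du$, because the step process with
values $V_{l+1}$ converges boundedly to $V(X)$. Hence $N^\tau$ converges weakly to
\[
\int_s^tV(X_u)\cdot dZ_u+\int_s^t\Div V\,du-\int_s^tV\cdot b_u\,du .
\]
Both this limit and its first term have $L^2$ norm at most
$(\E\int_s^t|V|^2du)^{1/2}$, which proves \eqref{diverror}.
\end{pf}

\section{Oscillations of the accumulated phase}

In this section we study $H:=H_n$, which satisfies $H(X_u)=h^n_u$. We fix $0<s<t$.
The letter $C$ denotes constants which may depend on $d,\gamma,s,t$ and on the
cut-off level $M$ introduced below, but on no other parameter.

\subsection{Two identities}

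Set $A_j=R_j^{-1}a(x_j)$, and define on $U^n$
\[
\Phi=\frac1{\sqrt n}\sum_{j<n}A_j,\qquad
S=\frac1n\sum_{j<n}|a(x_j)|^2,\qquad
G=\frac1n\sum_{j<n}\operatorname{div}a(x_j),\qquad
Q=\frac1{n^{3/2}}\sum_{j<n}|x_j|^{-3}.
\]

\begin{lemma}\label{identities}
For every smooth $w:U^n\to\C$ and every integer $k$,
\begin{align}
\frac1n\cL(wH^k)&=H^k\Big[\frac w2\big(ikG-k^2|\Phi|^2\big)
+ik\frac{Dw}{\sqrt n}\cdot\Phi+\frac{\cL w}n\Big],\label{idL}\\
\frac1{\sqrt n}\Div(wH^kJ\Phi)&=H^k\Big[\frac w2\big(|\Phi|^2-S\big)
+\frac{Dw}{\sqrt n}\cdot J\Phi\Big].\label{idDiv}
\end{align}
\end{lemma}

\begin{pf}
Locally, $H=e^{i\theta}$ with $\theta=\sum_{j<n}\phi(x_j)$. We have
$D\theta=\sqrt n\,\Phi$ and $\cL\theta=nG/2$. Identity \eqref{idL} follows from the
chain rule and \eqref{product}.

For \eqref{idDiv}, write $D_ef=Df\cdot e$ and apply this operator entrywise to
vectors and matrices. Locally $R_j=\exp(J\sum_{l<j}\phi(x_l))$, so that
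$D_eR_j^{-1}=-(\sum_{l<j}A_l\cdot e)\,JR_j^{-1}$. Since $J^2=-\mathrm{Id}$ and $J$
commutes with $R_j$,
\[
D_e(JA_j)=\Big(\sum_{l<j}A_l\cdot e\Big)A_j+R_j^{-1}J\,\nabla^2\phi(x_j)\,R_je .
\]
Take the scalar product with $e$ and sum over $e$. The last term contributes
$\operatorname{tr}(J\nabla^2\phi)=0$. Thus $\Div(JA_j)=\sum_{l<j}A_l\cdot A_j$, and
\[
\frac1{\sqrt n}\Div(J\Phi)=\frac1n\sum_{l<j<n}A_l\cdot A_j=\frac12\big(|\Phi|^2-S\big).
\]
Finally, $DH^k\cdot J\Phi=0$ because $\Phi\cdot J\Phi=0$. Now \eqref{product} gives
\eqref{idDiv}.
\end{pf}

\subsection{Cut-off functions and an a priori estimate}

\begin{lemma}\label{cutoff}
Let $M\ge1$ and $n\ge1$.
\begin{itemize}
\item[(1)] For $u>0$, we have $\Pp(Q(X_u)>M)\le2u^{-1}M^{-2/3}$.
\item[(2)] On $\{Q\le4M\}$, each $f\in\{Q,S,G\}$ satisfies $|Df|\le C\sqrt n$ and
$|\cL f|\le Cn$.
\end{itemize}
\end{lemma}

\begin{pf}
(1) We have $\Pp(|Z_u|\le r)\le r^2/(2u)$, and hence
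$\E[|Z_u|^{-3};|Z_u|>r]\le3/(2ur)$. A union bound and Markov's inequality give
\[
\Pp(Q(X_u)>M)\le\frac{nr^2}{2u}+\frac3{2uMr\sqrt n}.
\]
Take $r=M^{-1/3}n^{-1/2}$.

(2) Each $f$ has the form $n^{-p/2}\sum_j\psi(x_j)$, where $p\in\{2,3\}$ and $\psi$
is smooth and homogeneous of degree $-p$. Therefore
\[
|Df|\le Cn^{-p/2}\sum_j|x_j|^{-p-1},\qquad |\cL f|\le Cn^{-p/2}\sum_j|x_j|^{-p-2}.
\]
For $r\ge3$ we have $\sum_j|x_j|^{-r}\le(\sum_j|x_j|^{-3})^{r/3}=n^{r/2}Q^{r/3}$,
which gives both bounds.
\end{pf}

By a \emph{cut-off} we mean a function $w=g(Q,S,G)$, where $g:\R^3\to\C$ is smooth
and vanishes when its first variable is at least $4M$. Such a function vanishes as
soon as some $|x_j|$ is smaller than $(4M)^{-1/3}n^{-1/2}$. For fixed $n$, the real
and imaginary parts of $wH^k$ and of $wH^kJ\Phi$ therefore extend by zero to smooth,
bounded and Lipschitz maps on $(\C^d)^n$. In particular, Proposition
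\ref{divergence} applies to $wH^kJ\Phi$. By the chain rule and Lemma
\ref{cutoff}(2),
\begin{equation}\label{chain}
|w|+\frac{|Dw|}{\sqrt n}+\frac{|\cL w|}n\le C\max_{|\alpha|\le2}|\partial^\alpha g|(Q,S,G).
\end{equation}

\begin{lemma}\label{apriori}
Let $v$ be a real cut-off with $|v|+|Dv|/\sqrt n\le\kappa$. Then
\[
\E\int_s^tv^2|\Phi|^2du\le2\,\E\int_s^tv^2S\,du+C\kappa^2 .
\]
\end{lemma}

\begin{pf}
Denote the left-hand side, which is finite, by $y^2$. Identity \eqref{idDiv} with
$k=0$ and $w=v^2$ reads
\[
v^2|\Phi|^2=v^2S+\frac2{\sqrt n}\Div(v^2J\Phi)-4v\frac{Dv}{\sqrt n}\cdot J\Phi .
\]
Integrate over $[s,t]$ and take expectations. By Proposition \ref{divergence} and
the Cauchy--Schwarz inequality, each of the last two terms contributes at most
$C\kappa y$. Thus $y^2\le\E\int_s^tv^2S\,du+C\kappa y$, and the claim follows.
\end{pf}

From now on, $\pi$ denotes a partition of $[s,t]$ into finitely many intervals. We
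apply Proposition \ref{divergence} on each $I\in\pi$ and concatenate the resulting
processes. This gives a process $b$ on $[s,t]$ which still satisfies
\eqref{energy}. We write $o(1)$ for random variables which tend to $0$ in
$L^2(\Pp)$ as $n\to\infty$, all other parameters being fixed.

\begin{lemma}\label{integrated}
Let $w=g(Q,S,G)$ be a cut-off, where $g$ does not depend on $n$ and is bounded
together with its first and second derivatives. Suppose that
$\E\int_s^t|w|^2|\Phi|^2du$ is bounded in $n$. Then, for $I\in\pi$ and
$k\in\mathbb Z$,
\[
\int_I\frac1n\cL(wH^k)\,du=o(1),\qquad
\int_I\frac1{\sqrt n}\Div(wH^kJ\Phi)\,du=\int_IwH^k\,J\Phi\cdot\frac{b_u}{\sqrt n}\,du+o(1).
\]
\end{lemma}

\begin{pf}
We have $|D(wH^k)|\le|Dw|+|k|\sqrt n\,|w||\Phi|$. By \eqref{ito} and \eqref{chain},
$\int_I\cL(wH^k)\,du$ is the sum of a bounded variable and a stochastic integral
with $L^2$ norm $O(\sqrt n)$. This proves the first assertion. The second is
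\eqref{diverror} divided by $\sqrt n$.
\end{pf}

\subsection{Oscillation estimates}

Put $\Theta=S-iG$. Fix a smooth function $\chi:\R\to[0,1]$ which equals $1$ on
$[-1,1]$ and vanishes outside $(-2,2)$. We treat separately the region where
$\Theta$ is large and the region where it is bounded. It will be important that the
constants do not depend on $\pi$.

\begin{proposition}\label{large}
Let $M\ge1$, $\Lambda\ge2$ and $W=\chi(Q/M)\big(1-\chi(|\Theta|/\Lambda)\big)$. Then,
for every $\pi$,
\[
\limsup_{n\to\infty}\sum_{I\in\pi}\E\Big|\int_IHW\,du\Big|\le C\Lambda^{-1/2}.
\]
\end{proposition}

\begin{pf}
Consider the cut-offs
\[
w=\frac W\Theta,\qquad
v=\frac{\chi(Q/(2M))\,\big(1-\chi(2|\Theta|/\Lambda)\big)}{|\Theta|}.
\]
On the support of $v$ we have $|\Theta|\ge\Lambda/2\ge1$, and on the support of $w$
we have $v=1/|\Theta|$. Hence \eqref{chain} and the inequality $S\le|\Theta|$ give
\[
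|w|+\frac{|Dw|}{\sqrt n}+\frac{|\cL w|}n\le Cv,\qquad
v+\frac{|Dv|}{\sqrt n}\le\frac C\Lambda,\qquad v^2S\le\frac2\Lambda .
\]
By Lemma \ref{apriori},
\begin{equation}\label{smallPhi}
\E\int_s^tv^2|\Phi|^2du\le C/\Lambda .
\end{equation}
Add \eqref{idL} and \eqref{idDiv} for $k=1$. The terms in $|\Phi|^2$ cancel, and
since $w\Theta=W$ we obtain
\[
\frac12HW=-\frac1n\cL(wH)-\frac1{\sqrt n}\Div(wHJ\Phi)
+H\Big[i\frac{Dw}{\sqrt n}\cdot\Phi+\frac{Dw}{\sqrt n}\cdot J\Phi+\frac{\cL w}n\Big].
\]
Lemma \ref{integrated} now yields
\[
\sum_{I\in\pi}\Big|\int_IHW\,du\Big|
\le C\int_s^t\Big(v|\Phi|\Big(1+\frac{|b_u|}{\sqrt n}\Big)+v\Big)du+o(1).
\]
Take expectations and use \eqref{smallPhi}, \eqref{energy} and the Cauchy--Schwarz
inequality.
\end{pf}

Where $\Theta$ is bounded, the divergence term is no longer small. It cannot,
however, be large for many powers of $H$ at once, because these powers are almost
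orthogonal.

\begin{proposition}\label{bounded}
Let $M\ge1$ and $v=\chi(Q/M)\chi(S/M)\chi(G/M)$. Then, for every $\pi$ and every
integer $K\ge1$,
\[
\limsup_{n\to\infty}\frac1K\sum_{k=1}^K\sum_{I\in\pi}\E\Big|\int_IH^kv^2S\,du\Big|
\le C\sqrt{\frac{\log(2K)}K}.
\]
\end{proposition}

\begin{pf}
Put $w=v^2$, $\mu(du)=w|\Phi|^2du$ and $\nu_I=|I|+\mu(I)$. By \eqref{chain} and
Lemma \ref{apriori},
\begin{equation}\label{mass}
\sum_{I\in\pi}\E[\nu_I]\le C .
\end{equation}
The functions $wG$ and $\cL w/n$ are bounded by $C$. Moreover,
$|Dw\cdot\Phi|/\sqrt n\le Cv|\Phi|\le C(1+w|\Phi|^2)$. Integrating \eqref{idL} over
$I$, using Lemma \ref{integrated} and dividing by $k^2/2$, we get
\begin{equation}\label{fourier}
\Big|\int_IH^k\,d\mu\Big|\le\frac C{|k|}\nu_I+o(1),\qquad k\ne0 .
\end{equation}
Let $\lambda_I$ be the largest eigenvalue of the Gram matrix
$(\int_IH^{k-l}d\mu)_{1\le k,l\le K}$. It is at most the largest absolute row sum,
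so \eqref{fourier} gives
\begin{equation}\label{gram}
\lambda_I\le C\log(2K)\,\nu_I+o(1).
\end{equation}

Next, set $\beta_u=(2Dv-vb_u)/\sqrt n$. Then $\E\int_s^t|\beta_u|^2du\le C$ by
\eqref{chain} and \eqref{energy}. Identity \eqref{idDiv} and Lemma \ref{integrated}
give
\begin{equation}\label{split}
\int_IH^kwS\,du=\int_IH^k\,d\mu+2B_{k,I}+o(1),\qquad
B_{k,I}:=\int_IH^kv\,J\Phi\cdot\beta_u\,du .
\end{equation}
For a unit vector $(c_k)$ of $\C^K$, the Cauchy--Schwarz inequality shows that
\[
\Big|\sum_{k=1}^Kc_kB_{k,I}\Big|^2
\le\int_I\Big|\sum_{k=1}^Kc_kH^k\Big|^2d\mu\,\int_I|\beta_u|^2du
\le\lambda_I\int_I|\beta_u|^2du .
\]
This holds pathwise for all $(c_k)$, so
$\sum_k|B_{k,I}|^2\le\lambda_I\int_I|\beta_u|^2du$. Consequently,
\[
\frac1K\sum_{k=1}^K\sum_{I\in\pi}\E|B_{k,I}|
\le\frac1{\sqrt K}\Big(\sum_{I\in\pi}\E[\lambda_I]\Big)^{1/2}
\Big(\E\int_s^t|\beta_u|^2du\Big)^{1/2}.
\]
By \eqref{mass} and \eqref{gram}, the upper limit of the right-hand side is at most
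$C\sqrt{\log(2K)/K}$. By \eqref{mass} and \eqref{fourier}, the term
$\int_IH^kd\mu$ in \eqref{split} contributes at most $C\log(2K)/K$. The proposition
follows.
\end{pf}

\section{Ergodic properties of scale invariant rotations}

We now prove the main results: ergodicity in every complex dimension, and mixing in
the plane. An application to conformal martingales closes the paper.

\subsection{Ergodicity result}

Let $\rho=\min(1,|a|^2)$, which is bounded and continuous on $U$. For $u>0$, put
\[
\sigma_u=\E[\rho(Z_u)\,|\,\cI].
\]
We define $\sigma$ through a regular conditional probability, so that it is a.s.\
continuous on $(0,\infty)$. By Birkhoff's theorem,
\begin{equation}\label{birkhoff}
\sigma_u=\lim_{n\to\infty}\frac1n\sum_{j<n}\rho(Z^j_u)\quad\text{a.s.}
\end{equation}
In particular, $\sigma$ is adapted.

\begin{lemma}\label{inactive}
Let $F\in L^2(\Pp;\C)$ satisfy $F\circ T=\lambda F$ with $|\lambda|=1$. Then the
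integrands in the It\^o representation of $F$ vanish $du\otimes\Pp$-a.e.\ on
$\{\sigma>0\}$.
\end{lemma}

\begin{pf}
Write $F-\E[F]$ as a sum of stochastic integrals with respect to the $d$ complex
coordinates of $Z$ and their conjugates. Let $\eta$ be either the integrand of one
of the coordinates, or the complex conjugate of the integrand of one of the
conjugates. Compose the representation with $T$. By uniqueness of the integrands,
\[
\gamma(Z)\,\eta\circ T=\lambda'\eta\qquad du\otimes\Pp\text{-a.e.},
\]
where $\lambda'$ is $\lambda$ in the first case and $\bar\lambda$ in the second.
Set $\zeta=\eta/|\eta|$ on $\{\eta\ne0\}$ and $\zeta=0$ elsewhere. Iteration gives
$h^n\,\zeta\circ T^n=(\lambda')^n\zeta$, and hence
\begin{equation}\label{cocycle}
y:=|\zeta|\,h^n=(\lambda')^n\,\zeta\;\overline{\zeta\circ T^n}.
\end{equation}

Fix $0<s<t$, and let $\pi_L$ be the partition of $[s,t]$ into $L$ equal intervals.
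Since $\zeta$ is bounded and measurable,
\[
\omega_L:=\sum_{I\in\pi_L}\frac1{|I|}\,\E\int_I\int_I|\zeta_u-\zeta_r|\,du\,dr
\longrightarrow0\qquad\text{as }L\to\infty .
\]
The process $\zeta\circ T^n$ has the law of $\zeta$. By \eqref{cocycle}, the same
quantity computed for $y$ is therefore at most $2\omega_L$, for every $n$.

Let $W$ be a Borel function on $U^n$ with $0\le W\le B$, and let $k\ge1$. We have
$|y|\le1$ and $\bar y_u^{\,k}H^k(X_u)=|\zeta_u|$. Thus, for $r\in I$,
\[
\Big|\int_IH^kW\,du\Big|\ge\operatorname{Re}\int_I\bar y_r^{\,k}H^kW\,du
\ge\int_I|\zeta_u|W\,du-Bk\int_I|y_r-y_u|\,du .
\]
Averaging over $r\in I$ and summing over $I$, we obtain
\begin{equation}\label{lower}
\E\int_s^t|\zeta_u|W\,du\le\sum_{I\in\pi_L}\E\Big|\int_IH^kW\,du\Big|+2Bk\,\omega_L .
\end{equation}

We use \eqref{lower} twice. First take $k=1$ and the function $W$ of Proposition
\ref{large}. Letting $n\to\infty$ and then $L\to\infty$ gives
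\begin{equation}\label{first}
\limsup_{n\to\infty}\E\int_s^t|\zeta_u|\,\mathbf 1_{\{Q\le M,\ |\Theta|\ge2\Lambda\}}\,du
\le C\Lambda^{-1/2}.
\end{equation}
Next take $W=v^2S$, where $v$ is the function of Proposition \ref{bounded} at the
level $\max(M,2\Lambda)$, and average \eqref{lower} over $k=1,\dots,K$. Letting
$n\to\infty$, then $L\to\infty$, then $K\to\infty$ gives
\begin{equation}\label{second}
\lim_{n\to\infty}\E\int_s^t|\zeta_u|\,S\,\mathbf 1_{\{Q\le M,\ |\Theta|\le2\Lambda\}}\,du=0 .
\end{equation}
Now $\min(1,S(X_u))\ge\frac1n\sum_{j<n}\rho(Z^j_u)$. Combining \eqref{birkhoff},
\eqref{first}, \eqref{second} and Lemma \ref{cutoff}(1), we find
\[
\E\int_s^t|\zeta_u|\,\sigma_u\,du\le C\Lambda^{-1/2}+2M^{-2/3}\log(t/s).
\]
Let $\Lambda\to\infty$ and then $M\to\infty$. The left-hand side vanishes for all
$0<s<t$, which proves the lemma.
\end{pf}

\begin{lemma}\label{positive}
If $\gamma$ is not constant, then a.s.\ $\sigma_u>0$ for all $u>0$.
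\end{lemma}

\begin{pf}
Since $U$ is connected, $\{\rho>0\}$ is a non-empty open cone. Fix $0<s<t$ and let
\[
\tau=t\wedge\inf\{u\ge s:\sigma_u=0\}.
\]
This is a bounded stopping time, and it is $\cI$-measurable. By Lemma
\ref{inactive} with $F=\tau$ and $\lambda=1$, the martingale $\E[\tau\,|\,\cF_u]$ is
constant on $[s,\tau]$. Hence $\tau=\E[\tau\,|\,\cF_\tau]=\E[\tau\,|\,\cF_s]$ is
$\cF_s$-measurable.

Let $E=\{s<\tau<t\}$. On $E$, the conditional law of $Z_\tau$ given $\cF_s$ is a
non-degenerate Gaussian law, so $\E[\rho(Z_\tau)\,|\,\cF_s]>0$. On the other hand,
$\tau$ and $E$ are $\cI$-measurable, and therefore
$\E[\rho(Z_\tau)\mathbf 1_E]=\E[\sigma_\tau\mathbf 1_E]=0$. Thus $\Pp(E)=0$. As $t$
is arbitrary, a.s.\ on $\{\sigma_s>0\}$ we have $\sigma_u>0$ for all $u\ge s$.

Finally, $\E[\rho(Z_s);\sigma_s=0]=0$, so $\sigma_s>0$ a.s.\ on $\{\rho(Z_s)>0\}$.
The probability of the latter event is positive and does not depend on $s$. By
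Blumenthal's zero--one law, a.s.\ $\rho(Z_{1/m})>0$ for infinitely many integers
$m$. This completes the proof.
\end{pf}

\begin{theorem}\label{ergodic}
Let $d\ge1$ and assume \textnormal{(A1)--(A2)}. The following are equivalent:
\begin{itemize}
\item[(1)] $\gamma$ is not constant;
\item[(2)] $T$ is weakly mixing;
\item[(3)] $T$ is ergodic.
\end{itemize}
\end{theorem}

\begin{pf}
Assume (1). By Lemmas \ref{inactive} and \ref{positive}, every eigenfunction has
zero integrands in its It\^o representation and is therefore constant. This is (2),
which implies (3). If $\gamma$ is constant, then $|Z_1|$ is a non-constant invariant
function, so (3) implies (1).
\end{pf}

\begin{remark}
Wiener measure has full support, and $\Omega$ is separable for locally uniform
convergence. Hence, for non-constant $\gamma$, almost every orbit of $T$ is dense
in $\Omega$. This is the counterpart for \eqref{T} of the theorem of Malric
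\cite{M}.
\end{remark}

\subsection{Mixing in the plane}

For $d=1$ the function $|a|^2$ is not integrable at the origin. Once ergodicity is
known, this places the system in the region covered by Proposition \ref{large}.

\begin{theorem}\label{mixing}
Let $d=1$, assume \textnormal{(A1)--(A2)}, and suppose that $\gamma$ is not
constant. Then $T$ is mixing of all orders. In particular, this holds for the planar
L\'evy transformation \eqref{planar}.
\end{theorem}

\begin{pf}
The function $|a|^2$ is continuous on $U$, homogeneous of degree $-2$ and not
identically zero. Thus $\E|a(Z_u)|^2=\infty$ for $u>0$. By Theorem \ref{ergodic} and
Birkhoff's theorem, $S(X_u)\to\infty$ a.s.\ as $n\to\infty$. Let $W$ be as in
Proposition \ref{large}. We have $W=1$ on $\{Q\le M,\ S\ge2\Lambda\}$. Hence that
proposition, for the trivial partition, and Lemma \ref{cutoff}(1) give
\[
\limsup_{n\to\infty}\E\Big|\int_0^th^n_u\,du\Big|
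\le s+C\Lambda^{-1/2}+2M^{-2/3}\log(t/s).
\]
Letting $\Lambda\to\infty$, then $M\to\infty$, then $s\to0$, we conclude that
\begin{equation}\label{decay}
\int_0^th^n_u\,du\longrightarrow0\quad\text{in }L^1(\Pp),\qquad t>0 .
\end{equation}

The remaining step is the argument of Prokaj \cite[Theorem 1]{P1}, applied to $p$
iterates instead of two. Let $f_1,\dots,f_p:[0,\infty)\to\C$ be deterministic step
functions with compact support. For $n_1<\dots<n_p$, consider the real martingale
$N=\sum_l\int_0^\cdot f_l(u)\cdot dZ^{n_l}_u$. Its total bracket is
\[
\langle N\rangle_\infty=\int_0^\infty\Big|\sum_l\overline{h^{n_l}_u}\,f_l(u)\Big|^2du,
\]
which is bounded uniformly in $n_1,\dots,n_p$. For $l<m$, the process
$h^{n_m}\overline{h^{n_l}}=h^{n_m-n_l}\circ T^{n_l}$ has the law of $h^{n_m-n_l}$.
By \eqref{decay}, $\langle N\rangle_\infty$ therefore converges in probability to
$\sum_l\int|f_l|^2du$ when all the gaps $n_{l+1}-n_l$ tend to infinity. Since
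$\E[\exp(iN_\infty+\frac12\langle N\rangle_\infty)]=1$, it follows that
\[
\E[e^{iN_\infty}]\longrightarrow\prod_{l=1}^p\exp\Big(-\frac12\int_0^\infty|f_l|^2du\Big).
\]
This is the required convergence for $F_l=\exp(i\int f_l\cdot dZ)$. The linear span
of such functions is dense in $L^p(\Pp)$, and $T$ preserves $\Pp$. H\"older's
inequality then extends the convergence to all bounded measurable $F_1,\dots,F_p$.
\end{pf}

\begin{remark}
The proofs do not use any loss of information under $T$, and $\gamma$ may be
arbitrarily close to a constant. We do not prove that \eqref{planar} is exact, as
the one-dimensional transformation is by Ling \cite{L}. Nor do we prove mixing for
$d\ge2$, where $|a(Z_u)|^2$ is integrable and $S(X_u)$ has a finite limit.
\end{remark}

\subsection{Invariant conformal martingales}

We end with the complex version of the characterization of Ocone martingales studied
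by Dubins, \'Emery and Yor \cite{DEY}. Its derivation from ergodicity follows their
argument.

\begin{theorem}
Assume \textnormal{(A1)--(A2)} and let $\gamma$ be non-constant. Let $N$ be a
continuous $\C^d$-valued local martingale with $N_0=0$. Suppose that its $2d$ real
coordinates are pairwise orthogonal and have a common bracket $A$ with
$A_\infty=\infty$. Then $\int\gamma(N)\,dN$ has the same law as $N$ if and only if
$N=B_A$ for a Brownian motion $B$ independent of $A$.
\end{theorem}

\begin{pf}
By the Dambis--Dubins--Schwarz theorem, $N=B_A$ for a unique Brownian motion $B$ in
$\C^d$, and $\int\gamma(N)\,dN=(TB)_A$. Each of these two martingales determines its
bracket and its Brownian motion by the same measurable map. They are therefore equal
in law if and only if $(TB,A)$ and $(B,A)$ are equal in law. This holds when $B$ and
$A$ are independent. Conversely, if it holds, then $(T^jB,A)$ has the law of $(B,A)$
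for every $j$. For bounded measurable $F$ and $F'$, Theorem \ref{ergodic} then gives
\[
\E[F(B)F'(A)]=\E\Big[\frac1n\sum_{j<n}F(T^jB)\,F'(A)\Big]
\longrightarrow\E[F(B)]\,\E[F'(A)],
\]
so $B$ and $A$ are independent.
\end{pf}

\end{document}
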